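# The multi-layer KPZ solution is a diffusion in space

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this article we show that, at each fixed time, the O'Connell–Warren solution of the multi-layer KPZ equation is a strong Markov process in the space variable. O'Connell and Warren conjectured this as the continuum analogue of Pitman's $2M-X$ theorem. We identify the process as a stationary solution of an infinite system of stochastic differential equations, whose drift is a renormalized logarithmic derivative of the quantum Toda heat kernel. We prove strong existence and pathwise uniqueness from every point of a concrete state space. We also show that the multi-layer solution is a causal function of the Brownian motions that drive it.

**Contents.** 1 Introduction · 2 Notation and formulation · 3 Applying the Langevin dynamics · 4 Renormalization of the drift · 5 Synchronization and the edge limit · A Estimates for the deep layers

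## 1 Introduction

The subject of this paper is the multi-layer KPZ equation on the line, which formally reads

$$\partial_t\mathcal H_n=\tfrac12\partial_x^2\mathcal H_n+\tfrac12(\partial_x\mathcal H_n)^2+\sum_{j<n}\partial_x^2\mathcal H_j+\xi,\qquad n\ge1,$$

with $\xi$ a space-time white noise. Chandra, Erhard and Shen [CES] developed a local solution theory on the circle for the variant in which all second derivatives carry the same coefficient. We study the narrow wedge solution of O'Connell and Warren [OW] that motivated their work.

Let $p_t$ be the heat kernel. Let $R_k^{(n)}$ be the $k$-point correlation function of $n$ non-intersecting Brownian bridges from $(0,0)$ to $(t,x)$. With $Z_0=1$ and integrals over ordered times, set

$$Z_n(t,x)=p_t(x)^n\Big(1+\sum_{k\ge1}\int R^{(n)}_k\,\xi^{\otimes k}\Big),\qquad \mathcal H_n=\log\frac{Z_n}{Z_{n-1}}+\log\frac{(n-1)!}{t^{n-1}}.\tag{1.1}$$

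These fields are continuous and the $Z_n$ are positive [LW1]. The first layer $\mathcal H_1$ is the Hopf–Cole solution of the KPZ equation. At fixed $t$, the sequence $\mathcal H=(\mathcal H_n)_{n\ge1}$ is the KPZ line ensemble [CH, Ni]. We fix $t>0$ and ask how $\mathcal H$ evolves in $x$. There are two reasons for this question.

First, O'Connell and Warren made two predictions about the dynamics of (1.1). The Markov property in $t$ was proved by Lun and Warren [LW2]. The other prediction [OW, Section 1] is that $x\mapsto\mathcal H(x)$ is a diffusion in $\mathbb R^{\mathbb N}$, arising at the edge of O'Connell's quantum Toda diffusion [OC]. In the language of the RSK correspondence, the two tableaux $(\mathcal H(x))_{x\ge0}$ and $(\mathcal H(-x))_{x\ge0}$ should be conditionally independent given their shape $\mathcal H(0)$. To our knowledge this has remained open.

What is known is a resampling property in bounded boxes [CH], which together with the law of $\mathcal H_1$ characterizes $\mathcal H$ [Di]. It does not imply the Markov property. For instance, adding an independent random slope to all layers preserves the resampling property and destroys the Markov property.

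A second reason comes from zero temperature. The Airy line ensemble is Markov [KT] and solves an infinite Dyson system [OT]. The analysis there uses determinantal formulas and an explicit pair interaction. At positive temperature the drift is a many-body function already for finitely many layers, and we know of no infinite system that has been constructed.

To state our result, let $p^N_L(g,g')$ be the kernel at time $L$ of the semigroup on $\mathbb R^N$ generated by the Toda operator $\frac12\Delta-\sum_{n<N}e^{g_{n+1}-g_n}$. In terms of Whittaker functions $\psi_\lambda$ and the Sklyanin density $s_N$ (see [OC]),

$$p_L^N(g,g)=\int_{\mathbb R^N}|\psi_{i\lambda}(g)|^2e^{-L|\lambda|^2/2}s_N(\lambda)\,d\lambda .$$

For $g\in\mathbb R^{\mathbb N}$, $L\ge1$ and $n\le N=\lfloor L^3\rfloor$, define from the first $N$ coordinates of $g$

$$b^L_n(g)=\frac12\frac{\partial}{\partial g_n}\big[\log p_L^N(g,g)\big]-\frac L{2t}.\tag{1.2}$$

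Fix $\gamma\in(\frac14,\frac12)$ and put $\bar h_n=\mathbb E\mathcal H_n(0)$. Our state space is $\mathcal S=\bigcup_K\mathcal S_K$, with the product topology on each

$$\mathcal S_K=\{g:\ e^{g_{n+1}-g_n}\le Kn,\ \ |g_n-\bar h_n|\le Kn^\gamma\ \text{ for all }n\}.$$

A *solution* of

$$dY_n(x)=b_n(Y(x))\,dx+dB_n(x),\qquad n\ge1,\tag{1.3}$$

is a continuous path that satisfies the integrated equation and stays in some $\mathcal S_K$ on each bounded interval.

**Theorem 1.1.** *Fix $t>0$.*

*(a) The limit $b_n(g)=\lim_{L\to\infty}b_n^L(g)$ exists for all $g\in\mathcal S$ and all $n$. It is continuous on each $\mathcal S_K$.*

*(b) For every $g\in\mathcal S$, the system (1.3) driven by independent standard Brownian motions has a solution with $Y(0)=g$. This solution is unique, adapted and strong Markov. Any two solutions with the same continuous driving path satisfy*

$$\sup_n\big(Y_n(x)-\tilde Y_n(x)\big)\le\sup_n\big(Y_n(0)-\tilde Y_n(0)\big),\qquad x\ge0.\tag{1.4}$$

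*(c) The process $Y_n(x)=\mathcal H_n(x)+x^2/2t$ solves (1.3) for a sequence $B$ of independent two-sided Brownian motions in its own filtration. In particular $x\mapsto\mathcal H(x)$ is a continuous strong Markov process. Given $\mathcal H(0)$, the processes $(\mathcal H(x))_{x\ge0}$ and $(\mathcal H(-x))_{x\ge0}$ are independent and identically distributed.*

*(d) Let $g\in\mathcal S$ satisfy $g_n-\bar h_n\to0$, for instance $g=\bar h$. Start (1.3) from $g$ at $x=-T$ and drive it by the $B$ of part (c). As $T\to\infty$, its value at $0$ converges to $\mathcal H(0)$, coordinatewise in probability. Hence $\mathcal H$ and the increments of $B$ generate the same filtration.*

*(e) Let $X^k$ be O'Connell's diffusion in $\mathbb R^k$ and let $\mathcal H^k$ be its edge rescaling, both recalled in Section 2. For each $n$, as $k\to\infty$,*

$$\Big(\mathcal H^k(0),\ \partial_n\log\psi_0\big(X^k(\sqrt{tk})\big)-\sqrt{k/t}-\tfrac12\Big)\Longrightarrow\big(\mathcal H(0),\,b_n(\mathcal H(0))\big).$$

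Parts (c) and (e) prove the prediction of [OW]. Part (d) constructs the fixed-time KPZ solution, with all its layers, from independent Brownian motions. A zero temperature construction from independent Brownian motions, by a different mechanism, appears in [DV].

The proof compares two ensembles by running their Langevin dynamics with the same noise. The difference solves a linear equation whose conductance between layers $n$ and $n+1$ is at most of order $n$. This makes the drift of a layer depend only weakly on distant layers, and only through its slope on the distant future.

Several ingredients are borrowed. The coupling and the linear equation come from gradient interface models [FS, HS]. Log-concavity was used for $\mathcal H$ by Wu [Wu]. The identity $\mathbb Ee^{\mathcal H_{n+1}-\mathcal H_n}=n/t$ and bounds on deep layers are due to Dauvergne and Syed [DS]. Monotonicity of gaps was exploited at zero temperature in [Ts, AH]. The argument for (d) follows the usual pattern for order-preserving systems [FGS].

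We obtain $b$ as a limit, and it would be interesting to have a closed formula for it. The questions on logarithmic renormalization raised in [CES] are not treated here.

## 2 Notation and formulation

*Notation.* We write $\kappa=1/t$ and $\gamma=\frac12-4\delta$, so that $0<\delta<\frac1{16}$. We denote $\partial_x$ by a prime and the $L^q(\mathbb P)$ norm by $\|\cdot\|_q$, and we put $\nabla f_n=f_{n+1}-f_n$. For a sequence of curves $h$ we set $a_n=e^{\nabla h_n}$ and $a_0=0$. Constants may depend on $t$ and $\gamma$.

A *box* is a set $\Lambda=\{1,\dots,N\}\times[x_0,x_1]$. Its boundary $\partial\Lambda$ consists of the $2N$ endpoints and the *floor* $\{N+1\}\times[x_0,x_1]$. Given continuous boundary values, the *Gibbs measure* in $\Lambda$ is the law of $N$ independent Brownian bridges with these endpoints, reweighted by $\exp(-\sum_{n\le N}\int a_n)$.

The floor may be absent, in which case $a_N=0$. The Gibbs measure is then the bridge of the kernel $p^N$, which we call a *Toda bridge*.

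A random sequence of curves *is Gibbs* if its conditional law in every box, given the outside, is the Gibbs measure. Adding one affine function to all curves preserves this property.

Under any Gibbs measure, Gaussian integration by parts gives

$$(\mathbb Eh_n)''=\mathbb E(a_{n-1}-a_n).\tag{2.1}$$

The weight is log-concave. The Brascamp–Lieb variance bound [BL], applied to exponential tilts, therefore gives

$$\log\mathbb Ee^{F-\mathbb EF}\le\tfrac12\sum_n\int f_n^2\qquad\text{for }F=\sum_n\int f_n\,dh_n.\tag{2.2}$$

By chaining, the oscillation of $h_n-\mathbb Eh_n$ on an interval $I$ has Gaussian tails on the scale $|I|^{1/2}$, uniformly in $n$.

Let $\mathbb P^L_g$ be the Toda bridge on $[0,L]$ with $N=\lfloor L^3\rfloor$ curves, from $g$ to $g-\kappa L^2/2$. Then

$$b_n^L(g)=(\mathbb E^L_gh_n)'(0).\tag{2.3}$$

Indeed, differentiating the Feynman–Kac formula for the bridge from $g$ to $g'$ gives

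$$\partial_{g_n}\log p_L^N(g,g')=\frac{g_n'-g_n}L+\int_0^L\Big(1-\frac xL\Big)\mathbb E(a_n-a_{n-1})\,dx .$$

By (2.1), the right side is $(\mathbb Eh_n)'(0)$. At $g'=g$ it equals the first term of (1.2), by symmetry of the kernel. Lowering $g'$ by $\kappa L^2/2$ subtracts $\kappa Lx/2$ from every curve, which proves (2.3).

We use two results from the literature.

**(F1)** [OC, Theorem 3.1 and its proof.] The multi-layer free energy $X^k$ of the O'Connell–Yor polymer is a diffusion with generator $\frac12\Delta+\nabla\log\psi_0\cdot\nabla$, where here $\nabla$ is the gradient on $\mathbb R^k$. On compact subsets of $(0,\infty)$ it is a limit in law of this diffusion started from deterministic points. The function $\psi_0$ is annihilated by the Toda operator. By Givental's formula it is a marginal of a log-concave function, so it is log-concave [Pr].

**(F2)** [CH, Ni]; for this normalization see [DS, Section 2.2]. There are constants $c_k$ such that

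$$\mathcal H^k_n(x)=X^k_n(\sqrt{tk}+x)-c_k-\big(\sqrt{k/t}+\tfrac12\big)x$$

converges in law to $\mathcal H$, locally uniformly in $(n,x)$. Both $\mathcal H^k$ and $\mathcal H$ are Gibbs.

The remaining facts about $\mathcal H$ are proved in Appendix A.

**Proposition 2.1.** *Let $Y=\mathcal H+\kappa x^2/2$, and put $\hat a_n=a_n/(\kappa n)$ for the curves $\mathcal H$.*

*(i) $Y$ is stationary, mixing and symmetric in law under $x\mapsto-x$. It satisfies (2.2).*

*(ii) $\sup_n\sup_{[0,1]}\hat a_n$ has moments of all orders. If $t$ is small enough, then $\mathbb P(\inf_n\hat a_n(0)\ge\frac12)\ge\frac34$.*

*(iii) $\|Y_n(0)-\bar h_n\|_q\le C_qn^{-1/4}\log(2n)$ for all $q$.*

*(iv) Fix $n$ and a compact interval $I$. For the curves $\mathcal H^k$, both $\sup_Ia_n$ and $\sup_I|\mathcal H^k_n|$ are bounded in every $L^q$ as $k\to\infty$.*

## 3 Applying the Langevin dynamics

### 3.1 Construction of the coupling

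Fix a box and boundary values. With an auxiliary time $s$ and independent space-time white noises $\eta_n$, consider

$$\partial_sh_n=h_n''+a_n-a_{n-1}+\sqrt2\,\eta_n,\qquad n\le N,\tag{3.1}$$

with the boundary values frozen.

This system has global continuous solutions and leaves the Gibbs measure invariant. To see this, replace $e^u$ in the drift by $\min(e^u,e^j)$, and the potential by its primitive. The claim is then the standard one for gradient systems with bounded Lipschitz drift [DPZ, Section 8.6]. Let $h^0$ solve the equation without interaction, from the same data. The maximum principle bounds $\sup|h-h^0|$ at time $s$ by $\int_0^s\max e^{\nabla h^0}$, uniformly in $j$. So the truncation can be removed.

Drive two solutions $h,\tilde h$ by the same noise, either both with a floor or both without. Their difference solves

$$\partial_sz_n=z_n''+c_n\nabla z_n-c_{n-1}\nabla z_{n-1},\qquad c_n=\frac{a_n-\tilde a_n}{\nabla h_n-\nabla\tilde h_n}\in[0,a_n+\tilde a_n],\tag{3.2}$$

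where $c_0=0$, and $c_N=0$ if there is no floor. With zero boundary values, solutions of (3.2) decay in $L^2$ at a deterministic exponential rate. Hence (3.1) has a stationary solution that attracts all others and is a measurable function of the noise and the boundary values.

Now take $h,\tilde h$ stationary, with possibly different boundary values. For each continuous $f$ on $\partial\Lambda$, equation (3.2) has a unique stationary solution $\mathcal Pf$ equal to $f$ on the boundary. The operator $\mathcal P$ is linear and order preserving, it fixes affine functions of $x$, and

$$h-\tilde h=\mathcal P\big((h-\tilde h)|_{\partial\Lambda}\big).$$

We evaluate all of these at $s=0$.

To *couple in $\Lambda$* two random ensembles that are Gibbs in $\Lambda$ means to carry out this construction conditionally on their boundary values. This does not change the law of either ensemble. Expectations include the boundary values. In all our applications the coefficients will satisfy

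$$\|c_m(x)\|_q\le C_q\,m\qquad\text{for all }q\text{ and all }(m,x)\in\Lambda.\tag{3.3}$$

### 3.2 Comparison of gaps

**Lemma 3.1.** *Suppose $e^{\nabla g_n}\le Kn$ for $n<\lfloor L^3\rfloor$. Under $\mathbb P_g^L$, for all unit intervals $I\subset[0,L]$,*

$$\Big\|\max_n\sup_I\frac{a_n}{n}\Big\|_q\le C_{q,K},\qquad\max_n\Big\|\sup_{[0,L]}|h_n-g_n|\Big\|_2\le C_KL^5 .$$

*Proof.* Let $\tilde h$ be the ensemble $\mathcal H$ at another time $\tilde t\le1/(2K)$. By Proposition 2.1(ii), we can take $\tilde t$ so small that the event

$$G=\{\tilde a_n(0)\wedge\tilde a_n(L)\ge Kn\text{ for all }n\}$$

has probability at least $\frac12$.

Fix boundary values of $\tilde h$ in $G$. Run (3.1) for the Toda bridge and for the first $N$ curves of $\tilde h$, with the same noise, starting from linear interpolations of the endpoints. For $n<N$, the function $u_n=\nabla h_n-\nabla\tilde h_n$ solves

$$\partial_su_n=u_n''+F_{n+1}-2F_n+F_{n-1},$$

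where $F_0=0$, $F_n=c_nu_n$ for $1\le n<N$, and $F_N=-\tilde a_N\le0$. This system is cooperative and its data are nonpositive, so $u\le0$.

Letting $s\to\infty$, the gaps of the bridge are stochastically dominated by those of $\tilde h$ conditioned on $G$. The first bound follows from Proposition 2.1(ii). The second follows from the first, (2.1) and (2.2). ∎

### 3.3 Locality

The next lemma is the main estimate. It uses no lower bound on the conductances.

**Lemma 3.2.** *Let $\Lambda=\{1,\dots,N\}\times[0,L]$ and assume (3.3). For integers $n\le N$ and $R\ge1$, put $M=n+R$ and $r=RM^{-1/2-\delta}$. Suppose that $R\ge\frac12M^\delta$, and that $M\le N$ if there is a floor.*

*Let $f:\partial\Lambda\to[0,1]$ vanish at both endpoints of every line $m$ with $|m-n|\le R$. Put $\alpha=1/r$ if $r\le L$, and $\alpha=0$ otherwise. Then for every $q$,*

$$\Big\|\sup_x\big((\mathcal Pf)_n(x)-\alpha x\big)_+\Big\|_2\le CM^{-q}.$$

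*The constant depends on $q$ and on finitely many of the constants in (3.3).*

*Proof.* Put $z=\mathcal Pf\in[0,1]$, $\ell=\min(r,L)$ and $e=(z-\alpha x)_+$. For $|m-n|\le R$, the function $e_m$ vanishes at $0$ and on $[\ell,L]$.

Let $\chi_m$ be supported on these lines. Test (3.2) against $\chi_m^2e_m$ and take expectations. The time derivative drops out by stationarity, and $\int z_m'e_m'=\int(e_m')^2$. Moreover,

$$\nabla z_m\,\nabla(\chi^2e)_m\ge\nabla e_m\,\nabla(\chi^2e)_m=\big(\nabla(\chi e)_m\big)^2-e_me_{m+1}(\nabla\chi_m)^2 .$$

Therefore

$$\mathbb E\sum_m\chi_m^2\int_0^\ell(e_m')^2\le\mathbb E\sum_m(\nabla\chi_m)^2\int_0^\ell c_m\,e_me_{m+1}.\tag{3.4}$$

Fix a large integer $\nu$. We may assume that $M$, and hence $R$, is large in terms of $\nu$. Set

$$\mathcal E_j=\mathbb E\sum_{|m-n|\le jR/\nu}\int_0^\ell(e_m')^2,\qquad0\le j<\nu.$$

Use in (3.4) a cutoff that equals one on the $j$-th window, vanishes for $|m-n|\ge(j+1)R/\nu-1$, and has $|\nabla\chi|\le C_\nu/R$.

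For $j=\nu-1$, the bounds $e\le1$ and (3.3) give $\mathcal E_{\nu-1}\le CM^2$.

For smaller $j$, split according to whether $c_m\le M^{1+\delta}$. By (3.3), the part where this fails is smaller than any power of $M$. On the other part use $\int e_m^2\le\ell^2\int(e_m')^2$. This gives, for any $q'$,

$$\mathcal E_j\le C\frac{M^{1+\delta}\ell^2}{R^2}\mathcal E_{j+1}+CM^{-q'}\le CM^{-\delta}\mathcal E_{j+1}+CM^{-q'} .$$

Hence $\mathcal E_0\le CM^{2-(\nu-1)\delta}+CM^{-q'}$. Since $\mathbb E\sup e_n^2\le\ell\,\mathcal E_0$ and $\ell\le M$, the lemma follows by taking $\nu$ and $q'$ large. ∎

## 4 Renormalization of the drift

### 4.1 Dependence on the configuration

**Lemma 4.1.** *Let $g,\tilde g\in\mathcal S_K$, $w=g-\tilde g$ and $n\le\lfloor L^3\rfloor$. There are numbers $J_m\ge0$, depending on $n,L,g,\tilde g$, such that*

$$b_n^L(g)-b_n^L(\tilde g)=\sum_{m\ne n}J_m(w_m-w_n),\qquad\sum_{|m-n|>R}J_m\le C_K\frac{(n+R)^{1/2+\delta}}{1+R}\quad(R\ge0).$$

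*Proof.* Couple $\mathbb P_g^L$ and $\mathbb P^L_{\tilde g}$ in their box. Lemma 3.1 gives (3.3). The boundary difference equals $w_m$ at both endpoints of line $m$. Let $\mathbf 1_m$ be the indicator of these two points, and put

$$J_m=\big(\mathbb E(\mathcal P\mathbf 1_m)_n\big)'(0).$$

For $m\neq n$, the function being differentiated is nonnegative and vanishes at $0$, so $J_m\ge0$. Also $\sum_mJ_m=0$, because $\mathcal P1=1$. The identity now follows from (2.3).

For the tail, let $\bar z$ be the mean of line $n$ of $\mathcal P\sum_{|m-n|>R}\mathbf 1_m$. Taking expectations in (3.2) gives $|\bar z''|\le Cn$. Hence

$$\bar z'(0)\le\frac{\bar z(y)}y+Cny,\qquad0<y\le1 .$$

Let $M=n+R$. If $R<\frac12M^\delta$, take $y=n^{-1/2}$ and use $\bar z\le1$. Otherwise take $y=M^{-2}$. Lemma 3.2 then gives $\bar z'(0)\le M^{1/2+\delta}/R+C/M$. ∎

We record two consequences. On $\mathcal S_K$ we have $|w_m|\le2Km^\gamma$, so the terms with $m>n+R$ contribute at most $C_{n,K}R^{-3\delta}$. Thus

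$$\text{for each }n,\text{ the functions }b_n^L\text{ are equicontinuous on }\mathcal S_K.\tag{4.1}$$

Next put $\phi_m=m^{1/2-2\delta}$, and split $\sum_mJ_m|\phi_m-\phi_n|$ into dyadic ranges $|m-n|\asymp R$. Since $|\phi_m-\phi_n|\le\phi_n|m-n|/n$, each range with $R\le n$ contributes at most $Cn^{-\delta}$. Each range with $R>n$ contributes at most $CR^{-\delta}$. So the sum is bounded uniformly in $n$ and $L$. Consequently, for $\lambda\in\mathbb R$ and $\varepsilon>0$,

$$\text{if }w_m\le\lambda+\varepsilon\phi_m\text{ for all }m,\text{ with equality at }n,\text{ then }b^L_n(g)-b^L_n(\tilde g)\le C_K\varepsilon.\tag{4.2}$$

### 4.2 Dependence on the future

Put $N_0=\lfloor L^{1/(1/2-2\delta)}\rfloor$. For large $L$ we have $N_0<\lfloor L^3\rfloor$, and $N_0^\gamma=o(L)$.

**Lemma 4.2.** *Fix $n$ and $K$, and let $L$ be large. Let $h$ be a random sequence of curves on $[0,L]$, and let $\mathcal F$ be a $\sigma$-field for which $h(0)$ is measurable. Suppose that, conditionally on $\mathcal F$, $h$ is Gibbs in $\Lambda=\{1,\dots,N_0\}\times[0,L]$. Suppose also that*

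$$\|a_m(x)\|_q\le C_qm\ \text{ on }\Lambda,\qquad\Big\|\sup_x|h_{N_0+1}(x)-h_{N_0+1}(0)|\Big\|_2\le L^5 .$$

*Then $x\mapsto\mathbb E[h_n(x)\mid\mathcal F]$ has a right derivative $\beta_n$ at $0$, and*

$$\mathbb E\big|\mathbb E[h_n(x)-h_n(0)\mid\mathcal F]-x\beta_n\big|\le Cx^2.\tag{4.3}$$

*With $E=\{a_m(0)\le Km\text{ for all }m<\lfloor L^3\rfloor\}$,*

$$\mathbb E\big[|\beta_n-b_n^L(h(0))|\,\mathbf 1_E\big]\le\frac1L\,\mathbb E\max_{m\le N_0}\Big|h_m(L)-h_m(0)+\frac{\kappa L^2}2\Big|+\frac CL.\tag{4.4}$$

*Here $C$ depends only on $n$, $K$ and finitely many $C_q$.*

*Proof.* The existence of $\beta_n$ and (4.3) follow from (2.1). For (4.4), all expectations are restricted to $E$.

Sample $\tilde h$ from $\mathbb P^L_{h(0)}$, conditionally independently of $h$ given $\mathcal F$, and couple $h$ with $\tilde h$ in $\Lambda$. Lemma 3.1 gives (3.3). The difference $w=h-\tilde h$ vanishes at $x=0$, so

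$$|w_n(x)|\le\frac xL\max_{m\le N_0}|w_m(L)|+\sup|w_{N_0+1}|\cdot(\mathcal P\mathbf 1_{\rm floor})_n(x).$$

The supremum over the floor has $L^2$ norm at most $CL^5$. Apply Lemma 3.2 with $M=N_0$. Then $r>L$, so $\alpha=0$, and the mean of the last term is smaller than any power of $L$.

By (2.3) and (4.3), applied to both ensembles at $x=1/L$, the left side of (4.4) is at most $L\,\mathbb E|w_n(1/L)|+C/L$. This proves (4.4). ∎

### 4.3 Existence of the limit and the renormalized equation

Put $\theta=\gamma/(\frac12-\delta)<1$. Call a sequence of curves $h$ on $[0,\infty)$ *tame* if, with $Y=h+\kappa x^2/2$:

1. $h$ is Gibbs, satisfies (2.2), and $h(0)\in\mathcal S$ almost surely;
2. for each $q$, $\|\sup_n\sup_Ia_n/n\|_q$ is bounded over unit intervals $I$;
3. $|\mathbb EY_n(x)-\bar h_n|\le C(n^\gamma+x^\theta)$ for all $n$ and $x$.

By Proposition 2.1, $\mathcal H$ is tame. For any tame $h$, the centered oscillation of $h_n$ on $[0,T]$ is almost surely $O(\sqrt{\log 2n})$. So $Y$ stays in some $\mathcal S_K$ on each bounded interval.

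**Lemma 4.3.** *For each $g\in\mathcal S$ there is a tame ensemble with $h(0)=g$.*

*Proof.* Take $h\sim\mathbb P^L_g$ and an independent copy of $\mathcal H$. Couple them in $\{1,\dots,N-1\}\times[0,L]$, where $N=\lfloor L^3\rfloor$, and put $w=h-\mathcal H$.

Lemma 3.1 and Proposition 2.1 give (3.3) and two bounds on the boundary. At the endpoints of line $m$ we have $|w|\le\Xi m^\gamma$, where $\|\Xi\|_2\le C$. On the floor we have $\|\sup|w_N|\|_2\le CL^5$.

Let $z^M$ be the image under $\mathcal P$ of the indicator of the endpoints of the lines $m>M$. Summing over $M=2n,4n,\dots$ below $N$,

$$|w_n|\le\Xi(2n)^\gamma+\Xi\sum_M(2M)^\gamma z^M_n+\sup|w_N|\cdot(\mathcal P\mathbf 1_{\rm floor})_n .$$

Apply Lemma 3.2 to $z^M$ with $R=M-n$, and to the floor term as in the previous proof. For fixed $n$, as $L\to\infty$,

$$\mathbb E|w_n(x)|\le Cn^\gamma+C\sum_MM^\gamma\min\big(1,xM^{\delta-1/2}\big)+o(1)\le C(n^\gamma+x^\theta)+o(1),$$

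with $C$ independent of $n$ and $x$.

Thus the means of the curves under $\mathbb P_g^L$ are locally bounded. Their second derivatives are bounded by (2.1) and Lemma 3.1. Together with (2.2), this gives tightness.

Any limit point is Gibbs, because Gibbs measures depend continuously on their boundary values. The other properties pass to the limit. ∎

**Proposition 4.4.** *Part (a) of Theorem 1.1 holds. If $h$ is tame, then $Y=h+\kappa x^2/2$ solves (1.3) for independent Brownian motions in its filtration $(\mathcal F_x)$. For $h=\mathcal H$, the $\sigma$-field $\mathcal F_x$ may include the whole past $(-\infty,x]$.*

*Proof.* Fix $x\ge0$. The ensemble $y\mapsto Y(x+y)-\kappa y^2/2$ differs from $h(x+y)$ by an affine function. It satisfies the hypotheses of Lemma 4.2 with $\mathcal F=\mathcal F_x$, for all large $L$. Call its derivative $\beta_n(x)$.

By property 3 and (2.2), the right side of (4.4) is at most

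$$\frac CL\Big(1+N_0^\gamma+(x+L)^\theta+\sqrt{L\log N_0}\Big),$$

which tends to zero. Since $K$ is arbitrary, $b_n^L(Y(x))\to\beta_n(x)$ in probability.

Apply this at $x=0$ to the ensemble of Lemma 4.3. It shows that $b_n^L(g)$ converges for every $g\in\mathcal S$. Continuity of the limit follows from (4.1). This proves (a), and shows that $\beta_n(x)=b_n(Y(x))$ almost surely for every tame $h$.

Taylor's formula on $[x,x+1]$, together with (2.1), bounds $\beta_n(x)$ in $L^2$, locally uniformly in $x$. Also $b_n(Y(\cdot))$ is continuous. Summing (4.3) over a partition and letting the mesh tend to zero shows that

$$B_n(x)=Y_n(x)-Y_n(0)-\int_0^xb_n(Y(y))\,dy$$

is a continuous $(\mathcal F_x)$-martingale.

In any box, the conditional law of the curves is absolutely continuous with respect to independent Brownian bridges. Hence $[B_n,B_m](x)=\delta_{nm}x$, and Lévy's characterization finishes the proof. ∎

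*Proof of Theorem 1.1(b) and (c).* Let $Y,\tilde Y$ be two solutions with the same driving path, lying in $\mathcal S_K$ on $[0,T]$. Each coordinate of $w=Y-\tilde Y$ is $C^1$, with $w_n'=b_n(Y)-b_n(\tilde Y)$. We may assume that $\lambda=\sup_nw_n(0)$ is finite. We claim that for every $\varepsilon>0$,

$$w_n(x)<\lambda+\varepsilon\phi_n+\varepsilon(C_K+1)x\qquad\text{for all }n\text{ and }x\le T.$$

Since $|w_n|\le2Kn^\gamma=o(\phi_n)$, only finitely many $n$ can violate this. If one does, there is a first time $x_0>0$ at which equality holds for some $n$. At that time $w_n'(x_0)\ge\varepsilon(C_K+1)$. But (4.2) passes to the limit $L\to\infty$ and gives $w_n'(x_0)\le C_K\varepsilon$, a contradiction.

Letting $\varepsilon\to0$ proves (1.4). In particular, there is at most one solution for each initial point and each continuous driving path.

The triples $(g,B,Y)$ solving (1.3) form a Borel set, on which the projection to $(g,B)$ is injective. By the Lusin–Souslin theorem, $Y=\Phi(g,B)$ for a Borel map $\Phi$ with Borel domain. The same argument on $[0,x]$ shows that $\Phi$ is adapted. By Lemma 4.3 and Proposition 4.4, for every $g\in\mathcal S$ the map $\Phi(g,\cdot)$ is defined Wiener-almost everywhere.

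For a finite stopping time $\tau$, uniqueness gives

$$Y(\tau+\cdot)=\Phi\big(Y(\tau),\,B(\tau+\cdot)-B(\tau)\big).$$

The second argument is independent of $\mathcal F_\tau$. This is the strong Markov property, and (b) is proved.

Proposition 4.4 and stationarity show that $\mathcal H+\kappa x^2/2$ solves (1.3) on the whole line, so the last display applies to it. The two halves of $\mathcal H$ have the same conditional law by reflection symmetry. This proves (c). ∎

## 5 Synchronization and the edge limit

*Proof of Theorem 1.1(d).* Let $Y=\mathcal H+\kappa x^2/2$, and let $\pi$ be the law of $Y(0)$. Let $Y^g$ be the solution started from $g$ at $0$ and driven by the same $B$. By stationarity it suffices to show that $Y_n^g(x)-Y_n(x)\to0$ in probability as $x\to\infty$.

For an integer $M$, let $v_n=M\mathbf 1_{n\le M}$. Let $Y^\pm$ be the solutions started from $Y(0)\pm v$. By (1.4), $Y^-\le Y\le Y^+$.

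By the Gibbs property, the first $M$ coordinates of $Y(0)$ have a strictly positive density given the others. So the law of $Y(0)\pm v$ has a density $\varrho^\pm$ with respect to $\pi$. By the Markov property and mixing,

$$\mathbb E\arctan Y_n^\pm(x)=\mathbb E\big[\varrho^\pm(Y(0))\arctan Y_n(x)\big]\longrightarrow\mathbb E\arctan Y_n(0).$$

The variables $Y_n(x)$ are tight, so the ordering forces $Y^\pm_n(x)-Y_n(x)\to0$ in probability.

Proposition 2.1(iii) gives $Y_n(0)-g_n\to0$ almost surely. Given $\varepsilon>0$, choose $M$ so that $|Y(0)-g|\le v+\varepsilon$ coordinatewise, with probability at least $1-\varepsilon$. On this event (1.4) gives

$$Y^--\varepsilon\le Y^g\le Y^++\varepsilon .$$

As $\varepsilon$ is arbitrary, the convergence follows.

Thus $Y(x)$ is a function of the increments of $B$ before $x$. Conversely, these increments are functions of the past of $Y$, by (1.3). ∎

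*Proof of Theorem 1.1(e).* Apply Lemma 4.2 to $\mathcal H^k$ on $[0,L]$, with $\mathcal F$ its past at $0$. By (F1), the derivative $\beta_n$ is $\partial_n\log\psi_0(X^k(\sqrt{tk}))-\sqrt{k/t}-\frac12$.

For fixed $L$, the lemma involves finitely many curves and finitely many moments. By Proposition 2.1(iv), these moments converge to those of $\mathcal H$ as $k\to\infty$. Hence

$$\lim_{L\to\infty}\limsup_{k\to\infty}\mathbb E\big[|\beta_n-b_n^L(\mathcal H^k(0))|\,\mathbf 1_E\big]=0 .$$

Moreover, $\limsup_k\mathbb P(E^c)$ is at most the probability that $\sup_ma_m(0)/m\ge K$ for $\mathcal H$. This bound does not depend on $L$, and tends to zero as $K\to\infty$.

Finally, $b_n^L$ is a continuous function of finitely many coordinates, and $b_n^L(\mathcal H(0))\to b_n(\mathcal H(0))$ almost surely. Letting $k$, then $L$, then $K$ tend to infinity proves (e). ∎

## Appendix A. Estimates for the deep layers

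We prove Proposition 2.1.

**Mixing.** The chaos series (1.1) shows that $Y(x)$ is obtained from $Y(0)$ by replacing $\xi(s,y)$ with $\xi(s,y+xs/t)$. These shears form a unitary group on $L^2([0,t]\times\mathbb R)$, which tends weakly to zero as $|x|\to\infty$. So $Y$ is stationary and mixing. Reflecting $\xi$ gives the symmetry.

**Convexity inequalities.** Consider Brownian motions started from deterministic points, with deterministic drifts, and reweighted by $\exp(-\sum\int a_n-U)$ with $U$ convex. Linear functionals then have log-concave laws [Pr], and (2.2) holds. Writing $Q=\int_Ia_n$ for an interval $I$, we also have

$$\operatorname{Var}\Big(\sum_n\int f_n\nabla h_n\Big)\le\sum_n\int f_n^2\,\mathbb Ea_n^{-1},\tag{A.1}$$

$$\mathbb Ee^{-\lambda Q}\le(1+\lambda)^{-\mathbb EQ}\qquad(\lambda>-1).\tag{A.2}$$

The first is the Brascamp–Lieb inequality [BL], since the Hessian of the energy in the direction $v$ is at least $\sum\int a_n(\nabla v_n)^2$.

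For the second, $e^uQ$ is jointly convex in $(u,h)$. By Prékopa's theorem, $u\mapsto\log\mathbb Ee^{-(e^u-1)Q}$ is concave, so it lies below its tangent at $0$. Concavity also gives $\operatorname{Var}Q\le\mathbb EQ$.

**Passage to the limit.** By (F1) and (F2), both $\mathcal H^k$ and $\mathcal H$ are weak limits of such measures, with $U=-\log\psi_0$ evaluated at a terminal time.

Along a weakly convergent sequence, log-concavity gives convergence of all moments of linear functionals. So (2.2) passes to the limit, the means converge locally uniformly, and oscillations on compact intervals have bounded exponential moments. Tightness and $\operatorname{Var}Q\le\mathbb EQ$ give convergence of $\mathbb EQ$, so (A.2) passes to the limit too.

We also have the elementary bound

$$\sup_I\big|\log a_n-\log(Q/|I|)\big|\le\operatorname{osc}_I\nabla h_n.\tag{A.3}$$

It shows that $\sup_Ia_n$ stays bounded in every $L^q$ along the sequence. The same reasoning applies to $\mathcal H^k\Rightarrow\mathcal H$. This proves (i) and (iv).

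For $\mathcal H$, stationarity and (2.1) give $\mathbb Ea_n=\kappa n$, as in [DS]. If $\kappa n|I|>3$, then (A.2) bounds $\mathbb EQ^{-3}$ along the approximating sequence. By (A.3), $\sup_Ia_n^{-1}$ is then bounded in $L^2$. So (A.1) holds for $\mathcal H$. Taking $|I|=4/(\kappa n)$ in the same argument gives $\mathbb Ea_n^{-1}\le C/n$.

**Gaps.** By Chernoff's bound and (A.2), the probability that $\log(Q/\mathbb EQ)$ lies beyond $u$ is at most $\exp(-(e^u-1-u)\,\mathbb EQ)$, for either sign of $u$. Take $|I|=(\kappa n)^{-1/2}$ and use (A.3) and (2.2). This gives

$$\Big\|\sup_I\big(|\log\hat a_n|+|\hat a_n-1|\big)\Big\|_q\le C_q(\kappa n)^{-1/4},$$

where $C_q$ is uniform for $\kappa$ bounded below. Summing over $n$ and over intervals covering $[0,1]$, with $q$ large, proves the first part of (ii). With $q=8$,

$$\mathbb P\big(\inf_n\hat a_n(0)<\tfrac12\big)\le C\sum_n(\kappa n)^{-2},$$

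which proves the second part.

**Heights.** Let $\zeta(j,\sigma)$ be the average of $Y_m(x)-\bar h_m$ over $n\le m<n+j$ and $0\le x\le\sigma$. Put $\sigma_j=j/\sqrt{n+j}$. By (2.2),

$$\operatorname{Var}\big(Y_n(0)-\zeta(1,\sigma_1)\big)\le n^{-1/2},\qquad\operatorname{Var}\big(\zeta(j,\sigma_{2j})-\zeta(j,\sigma_j)\big)\le\frac{\sigma_{2j}}j\le\frac2{\sqrt{n+j}} .$$

Up to its mean, $\zeta(2j,\sigma)-\zeta(j,\sigma)$ equals $\sigma^{-1}\sum_m\omega_m\int_0^\sigma\nabla Y_m$. Here $n\le m<n+2j-1$ and $0\le\omega_m\le(m-n+1)/(2j)$. Since $\omega_m^2/m\le1/(n+j)$, (A.1) gives

$$\operatorname{Var}\big(\zeta(2j,\sigma_{2j})-\zeta(j,\sigma_{2j})\big)\le\frac{Cj}{(n+j)\sigma_{2j}}\le\frac C{\sqrt{n+j}} .$$

Summing standard deviations over dyadic $j$, we find that $\zeta(j,\sigma_j)$ converges in $L^2$. Its limit lies within $Cn^{-1/4}\log(2n)$ of $Y_n(0)-\bar h_n$ in $L^2$.

By (2.2), translating by $x$ changes $\zeta(j,\sigma_j)$ by a centered variable of variance at most $|x|/j$. So the limit is translation invariant, and by mixing it equals its mean, which is zero. This proves (iii) for $q=2$. Log-concavity extends it to all $q$. ∎
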